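# Convergence of Dziuk's Algorithm for Mean Curvature Flow by Karcher Triangulations

Claude

*Autonomous unpublished manuscript*

## Introduction

### Overview

This paper proves convergence of the first finite element method for the mean curvature flow of closed surfaces. Dziuk (1991) proposed to move a polyhedron $\Gamma^m$ to $\Gamma^{m+1}=X(\Gamma^m)$, where the piecewise linear map $X$ solves

$$\int_{\Gamma^m}\frac{X-\mathrm{id}}{\tau}\cdot\phi+\int_{\Gamma^m}\nabla X\cdot\nabla\phi=0\qquad\text{for all piecewise linear }\phi .$$

For curves, the convergence analysis goes back to Dziuk (1994). For closed surfaces, Kovács, Li and Lubich (2019) proved convergence of a different scheme with elements of degree at least two. Li (2021) treated the time-continuous version of Dziuk's scheme with elements of degree at least six, and Bai and Li (2024) the fully discrete one with degree at least three. These proofs control the mesh by combining $L^2$ estimates with inverse inequalities, which requires a high degree. To our knowledge, the question has remained open for the original algorithm with flat triangles.

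We answer it with the technique of von Deylen (2014). He showed that Karcher's centre of mass identifies a curved manifold, up to second order, with the piecewise flat manifold that has the same edge lengths. This enters twice. The coefficients of Dziuk's scheme depend only on edge lengths, so the scheme extends to curved ambient spaces. In the analysis, each time step becomes a slightly perturbed Galerkin problem on a Karcher triangulation of the exact solution.

### Results

Consider a smooth mean curvature flow of closed submanifolds on $[0,T]$, of any dimension and codimension, in a Riemannian manifold. Start the algorithm on a shape-regular, quasi-uniform inscribed mesh of size $h$, with time step $\tau\le h$.

1. If $\tau\ge\kappa h^2$ for a suitable constant $\kappa$, then vertices and tangent planes converge with order $h$ in the maximum norm on all of $[0,T]$. The mesh stays shape-regular (5.1).
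2. Without a lower bound on $\tau$, the same holds up to a time $T_0>0$ independent of $h$ and $\tau$. This includes the time-continuous scheme (5.1, 5.2).
3. The restriction to short times in 2 is necessary. On a shrinking circle or periodic cylinder, the time-continuous scheme can collapse a shape-regular mesh long before the flow becomes singular, however fine the mesh is (6.1).

### Structure and Method

Part A fixes notation and defines the scheme, part B proves a linear estimate and analyses one time step, and part C draws the conclusions.

Following Bai and Li (2024), we project the vertices onto the exact solution at every step and split the error into normal and tangential parts. The normal part solves a discrete heat equation. We bound its gradient pointwise, and with no logarithmic loss, since a logarithm would make $T_0$ tend to zero with $h$.

The tangential part is driven by a force of size $h$ that oscillates on the mesh scale. This is just enough to deform the simplices at rate one. But each time step averages the force over a length $\sqrt\tau$, which lowers the rate to $h/(h+\sqrt\tau)$. So large time steps protect the mesh.

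## A. Preliminaries

### 1. Karcher Triangulations

**1.1 Situation.** Let $\Sigma_0$ be a closed connected $n$-dimensional submanifold of a Riemannian manifold $N$. Let $F_t:\Sigma_0\to N$, $0\le t\le T$, be a smooth family of embeddings, starting with the inclusion, such that $\partial_tF_t$ is the mean curvature vector $H$ of $\Sigma_t:=F_t(\Sigma_0)$.

We replace $N$ by a neighbourhood of the flow and embed it isometrically into some $\mathbb R^L$ (Nash 1956). Induced metrics are called $g$. We fix $\theta>0$. The constants $C$, and those hidden in $\lesssim$ and $O(\cdot)$, depend only on these data. The mesh size $h$ is always sufficiently small.

**1.2 Definition.** A piecewise flat metric on a pure $n$-dimensional simplicial complex $\mathcal K$ is *$(\theta,h)$-small* if all edges have length at most $h$ and all $n$-simplices have volume at least $\theta h^n$.

Let $\beta_i$ be the hat functions on $|\mathcal K|$, and assign to each vertex $i$ a point $q_i$ of a Riemannian manifold. The *Karcher map* $x$ sends $\xi\in|\mathcal K|$ to the minimiser of $\sum_i\beta_i(\xi)\operatorname{dist}^2(\cdot,q_i)$ (Karcher 1977). If $x$ is a homeomorphism, it is called a *Karcher triangulation*.

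**1.3 Fact** (von Deylen 2014, section 6). *Suppose that the distances $\operatorname{dist}(q_i,q_j)$ define a $(\theta,h)$-small metric $g^e$. For small $h$, the Karcher map is well defined, continuous and smooth on each simplex, with*

$$|x^*g-g^e|\le Ch^2,\qquad|\nabla dx|\le Ch .$$

*Here $C$ and the bound on $h$ depend only on $\theta$, the dimensions, the convexity radius, and bounds for the curvature tensor and its derivative.*

**1.4 Notation.** We fix a Karcher triangulation $x^0:|\mathcal K|\to\Sigma_0$ with vertices $p_i$ whose metric $g^e$ is $(\theta,h)$-small. Unmarked lengths and integrals refer to this metric. Another metric is *uniform* if it is equivalent to $g^e$ up to constants.

Let $S_h$ be the space of continuous piecewise linear functions, with scalar, vector or matrix values. We write

- $|\phi|_0$ for the maximum of $|\phi|$ on each simplex, and $|\phi|_1:=|\phi|_0+|d\phi|$;
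- $\|\phi\|$ for the supremum norm, and $\|\phi\|_1:=\|\phi\|+\|d\phi\|$;
- $\phi*\psi\in S_h$ for the function with nodal values $\phi_i\psi_i$.

On $S_h$ we have $h|d\phi|\lesssim|\phi|_0$, and $|\phi|_0$ and $|\phi|$ have comparable $L^p$ norms on each simplex. Interpolating $(\phi-\phi(\xi))\psi$ for a fixed point $\xi$ shows

$$|\phi*\psi-\phi\psi|\lesssim h|d\phi|\,|\psi|_0,\qquad|d(\phi*\psi)-\phi\,d\psi|\lesssim|d\phi|\,|\psi|_0 .\tag{1.4a}$$

For a metric $\gamma$, put $(\phi,\psi):=\int\phi\cdot\psi\,\mathrm{dvol}_\gamma$ and $a(\phi,\psi):=\int\langle d\phi,d\psi\rangle_\gamma\,\mathrm{dvol}_\gamma$.

**1.5 Lemma.** *Let $q\in S_h$ have nodal values in $\Sigma_t$, and suppose that the metric $\langle dq,dq\rangle$ is uniform. Let $x$ be the Karcher map into $\Sigma_t$ with these vertices, $\chi:=q-x$, and $P$ the projector onto $T\Sigma_t$. Then*

$$|\chi|\lesssim h^2,\qquad|d\chi|\lesssim h,\qquad|d(P(x)\chi)|\lesssim h^2,\qquad|\langle dq,dq\rangle-x^*g|\lesssim h^2 .$$

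*All but the third estimate also hold for Karcher maps into $N$.*

*Proof.* Chords and geodesic distances differ by a factor $1+O(h^2)$, and hence so do the flat metrics they define. Thus 1.3 applies and gives the last estimate.

As a map into $\mathbb R^L$, $x$ has the Hessian $\nabla dx+\mathrm{II}(dx,dx)$ on each simplex. This is bounded, which gives the first two estimates. If $P_0$ is the value of $P$ at a vertex, the Hessian of $P_0x$ is $O(h)$. Hence $|P_0\,d\chi|\lesssim h^2$, and the third estimate follows from $P(x)=P_0+O(h)$. ∎

**1.6 Observation.** The maps $F_t\circ x^0:|\mathcal K|\to\mathbb R^L$ are uniformly bi-Lipschitz. So is every Lipschitz map whose differential is close enough to theirs. If such a map takes values in $\Sigma_t$, it is onto $\Sigma_t$ by invariance of domain.

The same argument shows that $x^0$ is a homeomorphism under the customary hypothesis that the nearest point projection maps the inscribed polyhedron bijectively onto $\Sigma_0$.

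### 2. The Algorithm

**2.1 Definition.** Given vertices $X_i\in N$, let $M_{ij}:=(\beta_i,\beta_j)$ and $W_{ij}:=-a(\beta_i,\beta_j)$ be taken in the flat metric with edge lengths $\operatorname{dist}(X_i,X_j)$. Let $\mathcal P_{ij}$ be the parallel transport from $X_j$ to $X_i$. One *step of Dziuk's algorithm* finds $v_i\in T_{X_i}N$ with

$$\sum_jM_{ij}\mathcal P_{ij}v_j+\tau\sum_jW_{ij}(v_i-\mathcal P_{ij}v_j)=\sum_jW_{ij}\exp_{X_i}^{-1}X_j\tag{2.1a}$$

and puts $X_i^+:=\exp_{X_i}(\tau v_i)$. Starting from $X_i^0=p_i$, this yields vertices $X_i^m$ at the times $t_m=m\tau$. The discrete surface $\Gamma^m$ is the image of their Karcher map into $N$.

The *time-continuous scheme* is (2.1a) with $\tau=0$ and $v_i=\dot X_i$. For Euclidean $N$, the algorithm is exactly the one in the introduction.

**2.2 Lemma.** *Regard $X$ and $v$ as elements of $S_h$ with values in $\mathbb R^L$. Suppose that $\gamma:=\langle dX,dX\rangle$ is uniform and $\tau\le h$. Then (2.1a) is uniquely solvable. For all $\phi\in S_h$ with $\phi_i\in T_{X_i}N$, the forms of $\gamma$ satisfy*

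$$|(v,\phi)+\tau a(v,\phi)+a(X,\phi)|\lesssim h\int(1+|v|_0)|\phi|_0 .$$

*Proof.* Let $\Pi_i$ project onto $T_{X_i}N$. For neighbouring vertices,

$$\exp^{-1}_{X_i}X_j=\Pi_i(X_j-X_i)+O(h^3),\qquad\mathcal P_{ij}v_j=\Pi_iv_j+O(h^2|v_j|).$$

We have $|M_{ij}|\lesssim h^n$ and $|W_{ij}|\lesssim h^{n-2}$. Passing to $\gamma$ changes these by $O(h^{n+2})$ and $O(h^n)$ respectively. Multiplying (2.1a) by $\phi_i$ and summing gives the estimate.

For a solution of the homogeneous system, the same computation gives $(v,v)+\tau a(v,v)\lesssim h(v,v)$. So $v=0$. ∎

**2.3 Notation.** For $y\in N$ near $\Sigma_t$, let $\pi$ be the nearest point of $\Sigma_t$ in $\mathbb R^L$. We use the following smooth functions of $(y,t)$:

- the displacement $U:=y-\pi$ and the label $Y:=F_t^{-1}(\pi)$;
- the orthogonal projectors $\Pi$ onto $T_yN$, $P$ onto $\Pi(T_\pi\Sigma_t)$, and $Q:=\Pi-P$;
- the velocity $V:=\Pi H(\pi)$.

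**2.4 Lemma.** *The functions $PU$ and $QU-U$ are quadratic forms in $U$ with smooth coefficients. For $v\in T_yN$, $w:=v-V$ and small $\tau$,*

$$U(\exp_y\tau v,t+\tau)=U+\tau(Qw+r),\qquad Y(\exp_y\tau v,t+\tau)=Y+\tau(DY\,Pw+r').$$

*Both $r$ and $r'$ have the form $\Phi U+\tau\Psi$ with smooth functions $\Phi,\Psi$ of $(y,t,v,\tau)$.*

*Proof.* A smooth function that vanishes whenever $y\in\Sigma_t$ has the form $\Phi U$: extend it to $\mathbb R^L$ and integrate its derivative from $\pi$ to $y$. This applies to $P(y)-P(\pi)$, and $PU=(P(y)-P(\pi))U$. Next, $U-\Pi U$ is the quadratic Taylor remainder of the nearest point projection onto $N$, expanded at $y$ and evaluated at $\pi$. This proves the first claim.

For $y\in\Sigma_t$ we have $DU\,v=Qv$ and $DY\,Qv=0$. Both $U$ and $Y$ are constant along the curves $t\mapsto F_t(p)$. So on $\Sigma_t$,

$$\partial_tU+DU\,v=Qw,\qquad\partial_tY+DY\,v=DY\,Pw.$$

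Now expand in $\tau$. ∎

## B. Main Constructions

### 3. A Pointwise Gradient Estimate

**Goal.** We bound the gradient of a solution of the discrete heat equation for slowly varying metrics. An energy estimate reduces this to bounding the mollified gradient, which we do by testing with the heat kernel of a Karcher triangulation.

**3.1 Definition.** Let $\eta\le h^{3/4}$. A uniform piecewise flat metric $\gamma$ is *$\eta$-admissible* if there is a Karcher triangulation $x$ of some $\Sigma_t$, as in 1.5, with $|\gamma-x^*g|\le\eta$.

**3.2 Fact** (Cheng, Li and Yau 1981). *The heat kernel of $\Sigma_t$ satisfies, for $0<s\le1$ and $j+j'\le3$,*

$$|\nabla_y^j\nabla_z^{j'}p_s(y,z)|\lesssim s^{-(n+j+j')/2}\exp\big(-\operatorname{dist}^2(y,z)/Cs\big).$$

*For $s\ge1$ these derivatives are bounded.*

**3.3 Situation.** Let $\gamma_1,\gamma_2,\dots$ be finitely many $\eta$-admissible metrics with $|\gamma_k-\gamma_{k-1}|\le\Lambda\tau$, where $\Lambda\ge1$. Their forms are $(\cdot,\cdot)_k$ and $a_k$. Let $\chi^k$ be Lipschitz functions with $|\chi^k|\le hb$ and $|d\chi^k|\le b$.

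Let $u^k\in S_h$, $u^0=0$ and $\bar\partial u^k:=(u^k-u^{k-1})/\tau$. Suppose that for constants $f$ and $G$,

$$|(\bar\partial u^k,\phi)_k+a_k(u^k+\chi^k,\phi)|\le\int f|\phi|_0+G|d\phi|\qquad\text{for all }\phi\in S_h.\tag{3.3a}$$

A norm without the index $k$ includes the maximum over $k$. Put $D:=b+G+hf$.

Let $\rho=Rh$ with a large number $R$, and assume $\Lambda\le\rho^{-2}$. In 3.4 and 3.5, hidden constants do not depend on $R$. For $z\in|\mathcal K|$, let $\omega\in S_h$ interpolate $\exp(-\operatorname{dist}(z,\cdot)/\rho)$, so that $|d\omega|\lesssim\omega/\rho$. Put

$$\|\phi\|_{z,\rho}^2:=\rho^{-n}\int\omega|\phi|^2,\qquad\mathcal N:=\max_{z,k}\|du^k\|_{z,\rho},\qquad\mathcal M:=\max_k\|d\,e^{s_0\Delta_k}u^k\| .$$

Here $\Delta_k$ is the Laplacian of the surface belonging to $\gamma_k$, and $s_0=(c_0\rho)^2$ with a small constant $c_0$ chosen in the next proof.

**3.4 Lemma.** *Situation as in 3.3. Then $h\|\bar\partial u^k\|_{z,\rho}\lesssim\mathcal N+D$ and $\mathcal N\lesssim\mathcal M+RD$.*

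*Proof.* Fix $z$. Let $\bar u^k$ be the mean of $u^k$ for the measure $\omega\,\mathrm{dvol}_k$, and put

$$E_k:=\rho^{-n}\int\omega|du^k|^2_{\gamma_k}\mathrm{dvol}_k,\qquad Z_k:=\rho^{-n}\int\omega|u^k-\bar u^k|^2\,\mathrm{dvol}_k .$$

Set $E_k=Z_k=0$ for $k\le0$.

*Ad primum:* Test (3.3a) with $\omega*\bar\partial u^k$. By (1.4a), the mass term is at least a constant times $\rho^n\|\bar\partial u^k\|_{z,\rho}^2$ when $R$ is large. The inverse inequality for the other terms gives

$$h\|\bar\partial u^k\|_{z,\rho}\lesssim E_k^{1/2}+D .\tag{3.4a}$$

*Ad secundum:* With the same test function, (1.4a) also gives

$$\rho^{-n}a_k(u^k,\omega*\bar\partial u^k)\ge\frac{E_k-(1+C\Lambda\tau)E_{k-1}}{2\tau}-\frac C\rho E_k^{1/2}\|\bar\partial u^k\|_{z,\rho}.$$

We absorb $\|\bar\partial u^k\|_{z,\rho}$ into the mass term and obtain

$$(E_k-E_{k-1})/\tau\lesssim\rho^{-2}(E_k+E_{k-1})+h^{-2}D^2 .\tag{3.4b}$$

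Next, test with $\omega*(u^k-\bar u^k)$. Replacing $*$ by the ordinary product in the mass term costs $C\rho^{n-1}(E_k^{1/2}+D)Z_k^{1/2}$, by (1.4a) and (3.4a). Since $u^k-\bar u^k$ has mean zero, the remaining mass term is at least $\rho^n(Z_k-(1+C\Lambda\tau)Z_{k-1})/2\tau$. Young's inequality gives

$$(Z_k-Z_{k-1})/\tau+E_k\lesssim\rho^{-2}(Z_k+Z_{k-1})+R^2D^2 .$$

Let $J:=\lceil\rho^2/\tau\rceil$, and sum over $m-J<k\le m$. The average of $E_k$ over these indices is then $\lesssim\rho^{-2}\max Z_k+R^2D^2$.

The same bound holds for $E_m$. This is trivial for $J=1$. Otherwise $J\tau\le2\rho^2$, and we sum (3.4b) starting from an index at which $E_k$ is at most its average. Therefore

$$\mathcal N\lesssim\rho^{-1}\max_{z,k}Z_k^{1/2}+RD.$$

It remains to bound $Z_k$. On the surface belonging to $\gamma_k$,

$$|u^k-e^{s_0\Delta_k}u^k|(y)\le\int_0^{s_0}\!\!\int|\nabla p_s(y,\cdot)|\,|du^k|\,\mathrm ds .$$

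By 3.2 and the Schur test, the norm $\|\cdot\|_{z,\rho}$ of this function is $\lesssim s_0^{1/2}\mathcal N$. The function $e^{s_0\Delta_k}u^k$ has Lipschitz constant $\lesssim\mathcal M$. So $Z_k^{1/2}\lesssim\rho(c_0\mathcal N+\mathcal M)$. We fix $c_0$ so small that $\mathcal N$ can be absorbed. ∎

**3.5 Lemma.** *Situation as in 3.3. For $\Lambda\le\lambda\le h^{-2}$,*

$$\mathcal M\lesssim\Big(\frac1R+h^{1/4}+\frac\Lambda\lambda\Big)(\mathcal N+D)+\frac{f+\eta\|\bar\partial u\|}{\lambda^{1/2}}+\frac G{(\lambda h^2)^{1/4}}+\lambda^{1/2}\|u\| .$$

*Proof.* Fix $m$, and identify $|\mathcal K|$ with the surface belonging to $\gamma_m$. Its forms carry the index $g$. For smooth $\psi$, put

$$[\psi]_j:=\int\sup_{B(y,2\rho)}\big(|\psi|+\dots+|\nabla^j\psi|\big)\,\mathrm dy .$$

For a unit vector $\xi$ at a point $y$, let $\psi_s:=d_yp_{s_0+s}(y,\cdot)\xi$. We have to estimate $(u^m,\psi_0)_g=d(e^{s_0\Delta}u^m)\xi$. By 3.2,

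$$[\psi_s]_j\lesssim e^{s/2}(\rho^2+s)^{-(1+j)/2}\qquad\text{for }j\le2 .$$

Define $\psi^{m+1}:=\psi_0$ and $\psi^k:=(1+\tau\lambda-\tau\Delta)^{-1}\psi^{k+1}$. Explicitly,

$$\tau\psi^k=\int_0^\infty\frac{(s/\tau)^{m-k}}{(m-k)!}e^{-s/\tau}\,e^{-\lambda s}\psi_s\,\mathrm ds\qquad(k\le m).$$

The Poisson weights in this formula sum to at most $1$. After multiplication by $(m-k)\tau$, they sum to at most $s$. Integrating over $s$ gives

$$\sum_k\tau[\psi^k]_0\lesssim\lambda^{-1/2},\qquad\sum_k\tau[\psi^k]_1\lesssim(\lambda h^2)^{-1/4},\qquad\sum_k\tau[\psi^k]_2\lesssim\rho^{-1},$$

$$\sum_k\tau\,(m-k)\tau\,[\psi^k]_j\lesssim\lambda^{(j-3)/2}\qquad(j\le2).$$

Summation by parts yields

$$(u^m,\psi_0)_g=\sum_{k=1}^m\tau\Big((\bar\partial u^k,\psi^k)_g+a_g(u^k,\psi^k)+\lambda(u^k,\psi^k)_g\Big).$$

The last term contributes $\lesssim\lambda^{1/2}\|u\|$. We turn the other two into the left-hand side of (3.3a) in five steps. Integrals of $du^k$ and $\bar\partial u^k$ against $\psi^k$ are estimated by Cauchy–Schwarz on balls of radius $\rho$.

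1. Replace $u^k$ by $u^k+\chi^k$ in $a_g$. Since $|a_g(\chi^k,\psi^k)|=|(\chi^k,\Delta\psi^k)_g|\lesssim hb[\psi^k]_2$, the total error is $\lesssim b/R$.

2. Replace $a_g$ by $a_k$. The metrics differ by $\lesssim\eta+\Lambda(m-k)\tau$, so the error is $\lesssim(\eta h^{-1/2}+\Lambda/\lambda)(\mathcal N+b)$.

3. Replace $(\cdot,\cdot)_g$ by $(\cdot,\cdot)_m$. The error is $\lesssim\lambda^{-1/2}\eta\|\bar\partial u\|$.

4. Replace $(\cdot,\cdot)_m$ by $(\cdot,\cdot)_k$. Let $\nu_k$ be the difference of the two volume densities. Since $\nu_m=0$ and $u^0=0$, the error equals
$$\sum_{k<m}\int u^k\big(\psi^k(\nu_k-\nu_{k+1})+\tau(\Delta\psi^k-\lambda\psi^k)\nu_{k+1}\big).$$
This is $\lesssim\Lambda\lambda^{-1/2}\|u\|\le\lambda^{1/2}\|u\|$.

5. Replace $\psi^k$ by its nodal interpolant. By 1.3, this changes values by $O(h^2)$ and gradients by $O(h)$, times the local $C^2$ norm. By 3.4, the error is $\lesssim h(\mathcal N+D)\sum_k\tau[\psi^k]_2\lesssim(\mathcal N+D)/R$.

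By (3.3a), what remains is $\lesssim\lambda^{-1/2}f+(\lambda h^2)^{-1/4}G$. ∎

**3.6 Proposition.** *There is a constant $C_1$ such that (3.3a) implies, for all $C_1\Lambda\le\lambda\le h^{-2}$,*

$$\|du\|\lesssim b+\lambda^{-1/2}(f+\eta\|\bar\partial u\|)+(\lambda h^2)^{-1/4}G+\lambda^{1/2}\|u\| .$$

*Proof.* Insert 3.5 into 3.4. Fix $R$, and then $C_1\ge R^2$, so large that $\mathcal N$ can be absorbed. The terms in $D$ are dominated by the right-hand side because $\lambda\le h^{-2}$. Finally, $\|du\|\lesssim R^{n/2}\mathcal N$, since $du^k$ is constant on each simplex. ∎

**3.7 Corollary.** *Let $\gamma$ be $\eta$-admissible, $\tau\le h$ and $\ell:=h+\sqrt\tau$. If $w\in S_h$ satisfies*

$$|(w,\phi)+\tau a(w,\phi)|\le\int f|\phi|_0+G|d\phi|\qquad\text{for all }\phi\in S_h,$$

*then $\|w\|+\ell\|dw\|\lesssim f+(h\ell)^{-1/2}G$.*

*Proof.* We first show

$$\ell\|dw\|\lesssim f+(h\ell)^{-1/2}G+\|w\|.$$

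For $\tau\le h^2$ this is the inverse inequality. Otherwise apply 3.6 to the single step $u^1=w$, with data $f/\tau$ and $G/\tau$, and with $\lambda=1/\tau$.

Next, test with $\omega*w$, where $\rho$ is now a large constant times $\ell$. By (1.4a) and the inverse inequality, we get $\|w\|_{z,\rho}\lesssim f+G/\ell$.

Every Lipschitz function satisfies

$$|w(z)|\lesssim s\|dw\|+s^{-n/2}\|w\|_{L^2(B(z,s))}\qquad(0<s\le1).\tag{3.7a}$$

Taking for $s$ a small constant times $\ell$ combines the two estimates. ∎

*Remark.* Weighted energies and regularised derivatives of Green's function are the classical tools for maximum norm estimates. See Rannacher and Scott (1982), Schatz, Thomée and Wahlbin (1998) and, on surfaces, Demlow (2009). The weighted mean in 3.4 is a device of Giaquinta and Struwe (1982).

### 4. A Single Time Step

**4.1 Situation.** Let $0<\tau\le h$, $t+\tau\le T$ and $B\ge1$. Constants $C_B$, and the bound on $h$, may depend on $B$. Constants hidden in $\lesssim$ may not. Put

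$$\ell:=h+\sqrt\tau,\qquad\varepsilon:=(h/\ell)^{1/2},\qquad\text{so that}\quad h\le\ell\le\varepsilon\le1 .$$

Let $X\in S_h$ have nodal values in $N$ near $\Sigma_t$. We write $u,q,Y,V,\Pi,P,Q\in S_h$ for the interpolants of the values of $U,\pi,Y,V,\Pi,P,Q$ at $(X_i,t)$. Thus $X=q+u$. The values of the smooth functions along a map $x$ are written $P(x)$, and so on. We assume

$$\|u\|_1\le Bh,\qquad\|Y-X^0\|_1\le\delta ,\tag{4.1a}$$

where $\delta$ is a small constant, independent of $B$, chosen in the next proof.

All forms refer to $\gamma:=\langle dX,dX\rangle$. We put $w:=v-V$, and mark quantities after the step by $+$.

**4.2 Lemma.** *Situation as in 4.1. Then $\gamma$ is uniform, and the Karcher map $x$ with vertices $q_i$ triangulates $\Sigma_t$. The metric $\gamma$ is $\eta$-admissible with $\eta=C_Bh$. For all $\phi\in S_h$,*

$$\Big|a(x,\phi)+\int\Delta x\cdot\phi\;\mathrm{dvol}_g\Big|\lesssim\int|u|_1|\phi|_0+C_Bh^2|d\phi| .\tag{4.2a}$$

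*Proof.* Since $q_i=F_t(Y_i)$, the differentials of $q$ and $X$ differ from that of $F_t\circ x^0$ by $\lesssim\delta+Bh$. So for small $\delta$, both maps are uniformly bi-Lipschitz by 1.6. By 1.5 the same holds for $x$, which is therefore a triangulation.

Again by 1.5,

$$\gamma=x^*g+\langle dx,du\rangle+\langle du,dx\rangle+O(C_Bh^2).$$

The function $P(x)u$ vanishes at the vertices, and its Hessian on each simplex is $O(|u|_1)$. Hence

$$P(x)\,du=-d(P(x))\,u+O(h|u|_1).$$

Since $dx$ is tangential, we obtain

$$\gamma=x^*g+\mathcal Au+O(C_Bh^2)\tag{4.2b}$$

with a smooth bundle map $\mathcal A$ on $\Sigma_t$. This shows admissibility.

Expand $a(x,\phi)$ accordingly. The leading term is $-\int\Delta x\cdot\phi\,\mathrm{dvol}_g$. The term linear in $u$ has the form $\int\mathcal A'(u,d\phi)\,\mathrm{dvol}_g$ with smooth $\mathcal A'$. As $u$ is Lipschitz on $\Sigma_t$, we may integrate it by parts, and (4.2a) follows. ∎

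**4.3 Lemma.** *Situation as in 4.1. Let $A\in S_h$ interpolate the values of a smooth function at the $X_i$. Then for all $\phi\in S_h$,*

$$|a(A,\phi)|\lesssim\int|\phi|_0+C_Bh|d\phi| .\tag{4.3a}$$

*If $A$ is one of $\Pi,P,Q$, then for all $\phi,\psi\in S_h$,*

$$|(\phi,A*\psi)-(A*\phi,\psi)|\lesssim h\int|\phi|_0|\psi|_0,$$

$$|a(\phi,A*\psi)-a(A*\phi,\psi)|\lesssim\int|\phi|_1|\psi|_0+C_Bh|\phi|_0|d\psi| .$$

*Proof.* We have $\|A-A(x)\|_1\le C_Bh$ and $|\gamma-x^*g|\le C_Bh$. So (4.3a) follows by integrating $a_g(A(x),\phi)$ by parts. The second estimate follows from (1.4a), because $A$ is symmetric and $|dA|\lesssim1$.

With the weights $W_{ij}$ of $\gamma$, the last difference equals

$$\sum_{i,j}W_{ij}\,\psi_i\cdot(A_j-A_i)\phi_j=-a(A,\Theta)+\sum_{i,j}W_{ij}\,\psi_i\cdot(A_j-A_i)(\phi_j-\phi_i),$$

where $\Theta_i=\psi_i\otimes\phi_i$. The last sum is $\lesssim\int|d\phi||\psi|_0$. For the other term, use (4.3a) and $|d\Theta|\lesssim|d\phi||\psi|_0+|\phi|_0|d\psi|$. ∎

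**4.4 Proposition.** *Situation as in 4.1, with $\chi=q-x$. For $A\in\{\Pi,P,Q\}$ and all $\psi\in S_h$,*

$$\begin{aligned}\big|(A*w,\psi)&+\tau a(A*w,\psi)+a(A*u+A(x)\chi,\psi)\big|\\&\lesssim\int\big(h+h|w|_0+\tau|dw|+|u|_1\big)|\psi|_0+C_Bh^2(1+|w|_0)|d\psi| .\end{aligned}$$

*Proof.* The function $\phi:=A*\psi$ may be used in 2.2. Insert $v=V+w$ and $X=x+\chi+u$.

The vector $\Delta x-H(x)$ is normal to $N$ at $x$, and $\phi_i$ is tangent to $N$ at $X_i$. Also $|X_i-x|+|V-H(x)|\lesssim h+|u|_0$ on each simplex. With (4.2a) and (4.2b), this gives

$$|(V,\phi)+a(x,\phi)|\lesssim\int(h+|u|_1)|\phi|_0+C_Bh^2|d\phi| .$$

By (4.3a), $\tau a(V,\phi)$ obeys the same bound. Hence

$$|(w,\phi)+a(\tau w+u+\chi,\phi)|\lesssim\int(h+h|w|_0+|u|_1)|\phi|_0+C_Bh^2|d\phi| .$$

Now move $A$ to the first argument. For $w$ and $\tau w+u$, use 4.3. For $\chi$, use $|d\chi|\lesssim h$ together with

$$d\phi=A(x)\,d\psi+O(|\psi|_0+C_Bh|d\psi|),\qquad d(A(x)\chi)=A(x)\,d\chi+O(h^2).\qquad∎$$

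**4.5 Corollary.** *Situation as in 4.1. Then*

$$\|w\|+\ell\|dw\|\le C_B\varepsilon,\tag{4.5a}$$

$$\|P*w\|+\ell\|d(P*w)\|\le C_B(h+\tau\|dw\|)\le C_B\,\ell\varepsilon .\tag{4.5b}$$

*Proof. Ad primum:* Take $A=\Pi$, so that $A*w=w$. The gradient of $A*u+A(x)\chi$ is at most $C_Bh$. By 3.7,

$$\|w\|+\ell\|dw\|\le C_B\big(h+h\|w\|+\tau\|dw\|+\varepsilon\big).$$

Since $\tau\le\ell^2$ and $\ell$ is small, the terms containing $w$ can be absorbed.

*Ad secundum:* Take $A=P$. Now the gradient of $P*u+P(x)\chi$ is at most $C_Bh^2$, by 2.4 and 1.5. So 3.7 gives the first inequality, and (4.5a) gives the second. ∎

**4.6 Proposition.** *Situation as in 4.1. There is a number $\Lambda=C_0(1+C_B\varepsilon)$, with $C_0\ge1$ independent of $B$, such that $\bar\partial u:=(u^+-u)/\tau$ satisfies, for all $\psi\in S_h$,*

$$|(\bar\partial u,\psi)+a(u^++Q(x)\chi,\psi)|\le\int\Lambda\big(h+|u|_1+|u^+|_1\big)|\psi|_0+h^{3/2}|d\psi| .\tag{4.6a}$$

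*Furthermore,*

$$\eta\|\bar\partial u\|\le\Lambda h,\qquad|\gamma^+-\gamma|\le\Lambda\tau,\qquad\|Y^+-Y\|_1\le C_B\varepsilon\tau .\tag{4.6b}$$

*Proof.* Regard the remainders in 2.4 as elements of $S_h$. By (4.5a), we have $\|v-V\|\le C_B\varepsilon$ and $\|dv\|\le C_B\varepsilon/\ell$. Therefore $r$ and $r'$ both satisfy

$$|r|_0\lesssim(1+C_B\varepsilon)(h+|u|_0),\qquad|dr|\le C_Bh\varepsilon/\ell=C_B\varepsilon^3 .\tag{4.6c}$$

In particular, $\tau|dr|\le C_Bh^{3/2}\ell^{1/2}$.

*Ad primum:* Take $A=Q$ in 4.4. By 2.4,

$$Q*w=\bar\partial u-r,\qquad\tau\,Q*w+Q*u=u^+-\tau r+(Q*u-u),$$

and $\|Q*u-u\|_1\le C_Bh^2$. So all coefficients of $|d\psi|$ add up to at most $C_B(h^2+h^{3/2}\ell^{1/2})\le h^{3/2}$.

For the coefficient of $|\psi|_0$, split $w=P*w+Q*w$ and use (4.5b):

$$\tau|dw|\le\tau|d(P*w)|+|du^+|+|du|+\tau|dr|\le C_B\varepsilon h+|du^+|+|du| .\tag{4.6d}$$

Together with (4.5a) and (4.6c), this proves (4.6a).

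*Ad secundum:* The first inequality follows from $\|\bar\partial u\|\le C_B\varepsilon$. The third follows from 2.4, (4.5b) and (4.6c).

For the second, write

$$X^+-X=\tau(V+P*w+Q*w)+\tau^2\Psi$$

with a smooth function $\Psi$ of $(X,v,\tau)$. The gradient of this difference is at most $C_B\tau\varepsilon/\ell$, so its square is at most $C_B\tau\varepsilon$. It remains to bound the products of $dX$ with the gradients of the four summands.

We have $|dV|\lesssim1$ and $|d(P*w)|+\tau|d\Psi|\le C_B\varepsilon$. At each vertex, $|Q_i\,dX|\le C_Bh$, because $dX=dx+O(C_Bh)$. Hence

$$|\langle dX,d(Q*w)\rangle|\le C_Bh\cdot|w|_0/h\le C_B\varepsilon .\qquad∎$$

## C. Applications

### 5. Convergence

**5.1 Theorem.** *Situation as in 1.1 and 1.4. There are positive constants $h_0,\kappa,T_0,C$, depending only on the flow and $\theta$, with the following property. Let $h\le h_0$ and $0<\tau\le h$. Put $T':=T$ if $\tau\ge\kappa h^2$, and $T':=T_0$ otherwise.*

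*Then Dziuk's algorithm is well defined for $t_m\le T'$. The surfaces $\Gamma^m$ are embedded, and their piecewise flat metrics are uniform. Moreover:*

1. *$\operatorname{dist}(X_i^m,F_{t_m}(p_i))\le Ch$ for all vertices.*
2. *The tangent planes of each simplex of $\Gamma^m$ at $X_i^m$ make an angle of at most $Ch$ with the tangent plane of $\Sigma_{t_m}$ at $F_{t_m}(p_i)$.*
3. *For all edges,*
$$\left|\frac{\operatorname{dist}(X_i^m,X_j^m)}{\operatorname{dist}(F_{t_m}(p_i),F_{t_m}(p_j))}-1\right|\le\frac{Ch}{h+\sqrt\tau}.$$

*Proof.* We prove (4.1a) by induction, for a number $B$ chosen below. It holds initially, because $u^0=0$ and $Y^0=X^0$. Suppose that it holds for the steps $0,\dots,m$, and that $t:=t_{m+1}\le T'$. Put

$$S:=\max_{k\le m+1}\|u^k\|_1 .$$

*The $L^2$ estimate.* Test (4.6a) for the step from $k-1$ to $k$ with $u^k$. Use $|d(Q(x)\chi)|\lesssim h$ and the bound on the change of $\gamma$. After Young's inequality and summation over $k$, the gradient terms are absorbed by the stiffness form. For $j\le m+1$ this leaves

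$$\|u^j\|_{L^2}^2\lesssim\Lambda^2\tau\sum_{k=1}^j\big(h^2+\|u^k\|_{L^2}^2\big).$$

By the discrete Gronwall lemma,

$$\|u^j\|_{L^2}\lesssim h\Lambda\sqrt t\,e^{C\Lambda^2t}.$$

*The pointwise estimate.* By 4.2 and 4.6, each component of $u^k$ is in Situation 3.3, with

$$b\lesssim h,\qquad f=\Lambda(h+2S),\qquad G=h^{3/2},\qquad\eta\|\bar\partial u\|\le\Lambda h .$$

Apply 3.6 with $\lambda$ equal to a large constant times $\Lambda^2$. The term $\lambda^{-1/2}\Lambda S$ is absorbed, so

$$S\lesssim h+\Lambda\max_k\|u^k\|.$$

Use (3.7a) with $s$ equal to a small constant times $1/\Lambda$. This gives a constant $C_2\ge1$, independent of $B$, with

$$S\le C_2h\Big(1+\Lambda^{2+n/2}\sqrt t\,e^{C_2\Lambda^2t}\Big).\tag{5.1a}$$

By (4.6b), we also have $\|Y^{m+1}-X^0\|_1\le C_B\varepsilon t$.

*Choice of the constants.* Let

$$B:=C_2\Big(2+(2C_0)^{2+n/2}\sqrt T\,e^{4C_2C_0^2T}\Big).$$

This fixes $C_B$.

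If $\tau\ge\kappa h^2$, then $\varepsilon\le\kappa^{-1/4}$. We choose $\kappa$ so large that $C_B\varepsilon\le\min(1,\delta/T)$. Then $\Lambda\le2C_0$, and (4.1a) holds for step $m+1$.

In any case, $\Lambda\le C_0(1+C_B)$. We choose $T_0\le T$ so small that $C_BT_0\le\delta$ and that the bracket in (5.1a) is at most $2$ for $t\le T_0$. Again (4.1a) holds for step $m+1$. This completes the induction.

*The error bounds.* From now on, $B$ is a constant. By (4.6d), $\tau\|dw\|\lesssim h$. So (4.5b) improves to

$$\|P*w\|\lesssim h,\qquad\|d(P*w)\|\lesssim h/\ell.$$

With 2.4 and (4.6c), summation over the steps gives

$$\|Y^m-X^0\|\lesssim h,\qquad\|d(Y^m-X^0)\|\lesssim h/\ell .$$

Since $X_i^m=F_{t_m}(Y_i^m)+u_i^m$, claims 1 and 3 follow.

By 1.5, the Karcher map that parametrises $\Gamma^m$ differs from $X^m$ by $O(h)$ in the norm $\|\cdot\|_1$. Also $\|X^m-x\|_1\lesssim h$, where $x$ is the triangulation of $\Sigma_{t_m}$ from 4.2. This gives claim 2, and it shows that $\Gamma^m$ is embedded. ∎

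**5.2 Corollary.** *For $h\le h_0$, the time-continuous scheme has a solution on $[0,T_0]$ with uniform metrics. It satisfies 5.1(1) and 5.1(2).*

*Proof.* Fix $h$ and let $\tau\to0$. The velocities are bounded by (4.5a), so a subsequence of the discrete solutions converges uniformly. The coefficients of (2.1a) are smooth on non-degenerate meshes. Hence the limit is the unique solution of the differential equation, and it inherits the estimates. ∎

*Remark.* For $\tau=h$, the error is $O(h)$ on all of $[0,T]$, and the relative error of the edge lengths is $O(\sqrt h)$. The order in 5.1(2) is the best possible for flat simplices on a curved surface.

### 6. Breakdown for Vanishing Time Steps

**Goal.** We show that $T_0$ cannot be replaced by $T$ in 5.2. Recall that the unit circle flows smoothly until time $1/2$.

**6.1 Proposition.** *For each $t_*>0$, there are arbitrarily fine polygons inscribed in the unit circle, with side ratios bounded independently of the mesh size, for which the time-continuous scheme collapses a side before time $t_*$. The same happens for triangulations of the round cylinder in $\mathbb R^2\times\mathbb R/\mathbb Z$.*

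*Proof. Ad primum:* Let $\alpha=\pi/J$ for a large integer $J$. Consider polygons in $\mathbb C$ that are symmetric in the lines $\mathbb R$ and $e^{i\alpha}\mathbb R$, with two vertices $z_1,z_2$ between them. The scheme preserves this symmetry.

Let the sides $\bar z_1z_1$, $z_1z_2$ and the following one have lengths $\alpha a$, $\alpha b$, $\alpha c$. Their unit tangents are $i$, $ie^{i\alpha s}$, $ie^{i\alpha}$ for some $s$. The scheme reads

$$\tfrac{\alpha a}6\big(2\dot z_1+\overline{\dot z_1}\big)+\tfrac{\alpha b}6(2\dot z_1+\dot z_2)=ie^{i\alpha s}-i,$$

$$\tfrac{\alpha c}6\big(2\dot z_2+e^{2i\alpha}\overline{\dot z_2}\big)+\tfrac{\alpha b}6(2\dot z_2+\dot z_1)=ie^{i\alpha}-ie^{i\alpha s}.$$

Write $\dot z_1=-x_1+i\alpha y_1$ and $\dot z_2=e^{i\alpha}(-x_2+i\alpha y_2)$. Up to errors $O(\alpha^2)$, the system becomes

$$\tfrac a2x_1+\tfrac b6(2x_1+x_2)=s,\qquad\tfrac a6y_1+\tfrac b6(2y_1+y_2-x_2)=-\tfrac12s^2,$$

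$$\tfrac c2x_2+\tfrac b6(2x_2+x_1)=1-s,\qquad\tfrac c6y_2+\tfrac b6(2y_2+y_1+x_1)=\tfrac12(1-s)^2 .$$

It is uniformly invertible for $(a,b,c)$ near $(0,\frac25,\frac65)$, including $a=0$. Differentiating the side vectors gives

$$\dot a=2y_1,\qquad\dot b=O(1),\qquad\dot c=-2y_2,\qquad\alpha^2b\,\dot s=x_2-x_1+O(\alpha^2).$$

To leading order, $x_2-x_1$ is a strictly decreasing affine function of $s$, because the mass matrix is positive definite. It vanishes at

$$s_*=\frac{a+b}{a+2b+c}.$$

An inscribed polygon has $s-s_*=O(\alpha^2)$. Since $\dot s_*=O(1)$, the equation for $s$ preserves this bound.

At $(a,b,c)=(0,\frac25,\frac65)$ and $s=s_*=\frac15$, we find

$$x_1=x_2=1,\qquad2y_1+y_2=\tfrac7{10},\qquad y_1+5y_2=\tfrac{19}5.$$

So $\dot a=2y_1=-\frac1{15}$ there. Hence $\dot a\le-\frac1{20}$ in a fixed neighbourhood of this point, for all small $\alpha$.

Start with the inscribed polygon whose sides subtend the arcs $\alpha a_0$, $\frac25\alpha$ and $(\frac65-a_0)\alpha$, where $a_0>0$ is small and independent of $\alpha$. The variables $a,b,c$ move with bounded speed, so they stay in that neighbourhood until $a$ vanishes. This happens before time $21a_0$.

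*Ad secundum:* Take the product of the polygon with a uniform subdivision of $\mathbb R/\mathbb Z$ of comparable size, and cut all rectangles by diagonals in the same way.

The hat functions over one polygon vertex are translates of each other and sum to its one-dimensional hat function. The axial coordinate is locally linear in the flat metric of the mesh. So the velocities of the polygon, with axial component zero, solve (2.1a). The mesh collapses at the same time as the polygon. ∎

*Remark.* For fixed $h$, the algorithm follows the time-continuous scheme as $\tau\to0$. So the statement of 5.1 on all of $[0,T]$ is false without some lower bound on $\tau$.

## D. Outlook

1. We have not shown that $h^2$ is the exact threshold for $\tau$. Nor does 6.1 rule out that suitably continued solutions converge as sets after the mesh has degenerated.
2. The distance from $\Gamma^m$ to $\Sigma_{t_m}$ is presumably of order $h^2+\tau$, up to logarithms. We prove only order $h$, and only for $\tau\le h$.
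3. The scheme of Barrett, Garcke and Nürnberg (2008) moves vertices tangentially on purpose. Proposition 3.6 should apply to its normal error, but its mesh needs a different argument.
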